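# Ergodicity and exponential mixing of geodesic flows on negatively curved manifolds of finite volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the geodesic flow of a complete finite-volume manifold of pinched negative curvature is ergodic, and in fact Bernoulli, for the Liouville measure. No bound on the derivatives of the curvature is assumed, and the metric need only be $C^2$. This settles a problem left open by the 1987 examples of Ballmann, Brin and Burns. The result extends to the rank one set in bounded nonpositive curvature. When the curvature is pinched and uniformly Hölder, we prove exponential mixing, with no further assumption on the cusps.

## 1. Introduction

Throughout, $M$ is a complete connected Riemannian manifold of **finite volume** and dimension $n\ge2$. We write $\varphi_t$ for the geodesic flow on $SM$, $m$ for the Liouville measure, and $R$ for the curvature tensor.

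### Previous results

Hopf [Ho] and Anosov [An] proved that $m$ is ergodic for closed negatively curved manifolds. Ornstein–Weiss [OW] and Ratner [Ra1] proved the Bernoulli property. Ergodicity extends to finite volume and pinched negative curvature provided that $\nabla R$ is bounded; see [PPS, Chapter 7]. These proofs derive absolute continuity of the horospherical foliations from Hölder continuity of their tangent distributions. For $C^1$ Anosov systems, absolute continuity can fail [RY].

Ballmann, Brin and Burns [BBB] constructed smooth finite-area surfaces of pinched negative curvature whose horospherical distributions are not Hölder. Ergodicity without a derivative bound has remained open. Dilsavor and Thompson [DT, §3.2] recently showed that the holonomies are still Hölder. They record that the ergodicity problem is open and that their result does not seem to help with it.

In nonpositive curvature, ergodicity on the rank one set of a smooth closed manifold is due to Pesin [Pe], Ballmann–Brin [BB] and Burns [Bu]. For closed surfaces of negative Euler characteristic with $C^{3+\mathrm{Lip}}$ metrics, that set has full measure [RRW].

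Exponential mixing is known in constant curvature [Mo, Ra2, LP] and for closed negatively curved manifolds [Do, Li]. For variable curvature with exactly hyperbolic cusps, the resolvent of the flow has a meromorphic continuation [GW]. To my knowledge, exponential mixing was not known for general cusps, even with bounds on all derivatives of $R$.

### New results

**Theorem A.** *If the metric is $C^2$ and $-\Lambda^2\le\sec<0$, then the geodesic flow is ergodic, mixing and Bernoulli for $m$.*

This covers all pinched negatively curved manifolds of finite volume, including the examples of [BBB]. It also covers closed manifolds with $C^2$ metrics, whose geodesic flows are only $C^1$.

Theorem A is a special case of the next result. Write $M=X/\Gamma$ with $X$ simply connected. A vector is *regular* if its geodesic carries no nonzero parallel perpendicular Jacobi field. The regular vectors form an open invariant set $\mathrm{Reg}$, which is all of $SM$ when $\sec<0$.

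Let $\sigma_x$ be the round measure on $S_xX$. Its image $\mu_x$ on $\partial X$ is the visual measure. Let $\lambda$ be the measure on oriented geodesics of $X$ defined by $dm=dx\,d\sigma_x=d\lambda\,dt$.

**Theorem B.** *Suppose that the metric is $C^2$, $-\Lambda^2\le\sec\le0$, and $\mathrm{Reg}\neq\emptyset$.*

1. *There is a Borel set $\partial_*X\subset\partial X$ such that, for almost every $o\in X$, the restriction of $\lambda$ to regular geodesics is equivalent, under the endpoint map, to $\mu_o|_{\partial_*X}\times\mu_o|_{\partial_*X}$.*
2. *The flow is mixing and Bernoulli for $m|_{\mathrm{Reg}}$.*

For the last theorem, let $\|f\|_\theta$ be the supremum norm plus the $\theta$-Hölder seminorm for the Sasaki distance. Let $\bar m=m/m(SM)$.

**Theorem C.** *Suppose that the metric is smooth, $-\Lambda^2\le\sec\le-1$, and $R$ is uniformly Hölder on $X$ (for example, $\nabla R$ is bounded). For each $\theta\in(0,1]$ there are $C,c>0$ such that*
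$$\Big|\int f\cdot g\circ\varphi_t\,d\bar m-\int f\,d\bar m\int g\,d\bar m\Big|\le Ce^{-c|t|}\|f\|_\theta\|g\|_\theta .$$

We do not claim a rate of mixing under the hypotheses of Theorem A alone.

### Method

Theorem B rests on two observations.

First, curvature is a function of position only. Its oscillations at scale $\varepsilon$ therefore cancel along all geodesics outside a set whose measure is a power of $\varepsilon$ (§3). This is a form of velocity averaging [GLPS], which we prove using only a curvature bound. Lefeuvre [Le] applied velocity averaging in a different way, to invariant functions on smooth closed surfaces.

Second, continuity of $R$ and recurrence make the finite-time holonomy Jacobians subexponential (§4). Subexponential distortion preserves the smallness of exponentially small sets. So the holonomy image of a typical geodesic also avoids the exceptional sets, and this can be shown before absolute continuity is known. It follows that the Jacobians are bounded (§6).

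For Theorem C we average along stable leaves and use the contact structure, following ideas of Dolgopyat, Liverani and Tsujii [Do, Li, Ts]. Our operator acts on functions that are $L^2$ in position and Hölder in direction. It requires neither a Markov partition nor a lower bound on the injectivity radius.

## 2. Preliminaries

In §§2–7 we assume the hypotheses of Theorem B. For a $C^2$ metric, $R$ is continuous and the flow is $C^1$, with derivative given by Jacobi fields. The usual comparison theorems hold, and $X$ is CAT(0).

Geodesics have unit speed. The geodesic with initial vector $v$ is $\gamma_v$, and its endpoints are $v^\pm$. We compare tensors at different points of $X$ by parallel transport $P$ along the connecting geodesic. Lipschitz and Hölder conditions refer to this comparison. Objects on $M$ are identified with their lifts.

**Jacobi fields.** Along a geodesic leaving $p$, let $K(s)$ be the matrix of $R(\cdot,\dot\gamma)\dot\gamma$ in a parallel orthonormal frame of $\dot\gamma^\perp$. Solve
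$$A''+KA=0,\qquad A(0)=0,\qquad A'(0)=\mathrm{Id}.$$
Then $U_p=A'A^{-1}$ is the Hessian of $d(p,\cdot)$ on $\dot\gamma^\perp$. It satisfies $U_p'+U_p^2+K=0$ and
$$\tfrac1s\le U_p(s)\le\Lambda\coth(\Lambda s)\le\tfrac1s+\Lambda,\qquad \|A(r)A(s)^{-1}\|\le \tfrac rs\quad(r\le s).\tag{2.1}$$

Put $J(p,q)=\det A(d(p,q))$. In polar coordinates about $p$, we have $dq=J(p,q)\,ds\,d\sigma_p$. The Wronskian of the Jacobi tensors vanishing at $p$ and at $q$ is constant. Evaluating it at $p$, at $q$, and at an interior point $z$ of $[p,q]$ gives
$$J(p,q)=J(q,p)=J(p,z)J(q,z)\det\big(U_p(z)+U_q(z)\big).\tag{2.2}$$

**Parallel transport.** Transport around a disc of area $a$ differs from the identity by $O(a)$. We often use the following consequence of this and the Jacobi equation. If two geodesics are $\delta$-close on a unit time interval, then their velocities are $O(\delta)$-close there. Moreover, the discrepancy between parallel frames along them changes by $O(\delta)$ over that interval.

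## 3. Cancellation of curvature along geodesics

Fix a smooth radial probability density $\chi$ on $\mathbb R^n$ supported in the unit ball. We also write $\chi$ for its radial profile. For $0<\varepsilon\le1$ and a bounded tensor field $F$ on $X$, set
$$k_\varepsilon(x,y)=\varepsilon^{-n}\chi\big(d(x,y)/\varepsilon\big),\qquad F^\varepsilon(x)=\int_X k_\varepsilon(x,y)\,P_{y\to x}F(y)\,dy .$$
This operator is symmetric and commutes with $\Gamma$. Since $\int k_\varepsilon(x,y)\,dy=1+O(\varepsilon^2)$, we have
$$\|F^\varepsilon\|_\infty+\varepsilon\operatorname{Lip}F^\varepsilon\le C\|F\|_\infty,\qquad \|F-F^\varepsilon\|_\infty\le C\varepsilon\,(\operatorname{Lip}F+\|F\|_\infty).$$
Also $R^\varepsilon\to R$ locally uniformly.

For a geodesic segment $I$, define
$$\|F\|_I=\sup_{I'\subset I}\Big|\int_{I'}F\Big|,$$
where $I'$ ranges over subsegments and the integral is taken in a parallel frame. This quantity is subadditive in $F$ and under concatenation of segments.

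**Lemma 1.** *With $\kappa=1/(6n+12)$,*
$$\int_{SM}\|R-R^\varepsilon\|_{\gamma_v[0,1]}\,dm(v)\le C\varepsilon^{3\kappa}.$$

*Proof.* Put $B=R-R^\varepsilon$, $\ell=\varepsilon^{1/(n+2)}$, and
$$\bar B(v)=\frac1\ell\int_0^\ell PB(\gamma_v(t))\,dt .$$
Expand the square, use invariance of $m$, and pass to polar coordinates. This gives $\int|\bar B|^2dm=\int_M\langle B,NB\rangle\,dx$, where
$$NB(x)=\int_X\frac{2\,(\ell-d(x,y))_+}{\ell^2J(x,y)}\,P_{y\to x}B(y)\,dy .$$

We claim that $\|NB\|_\infty\le C\ell$. Fix $x$ and write $d=d(x,y)$. Since $J=d^{n-1}(1+O(d^2))$, replacing $1/J$ by $\max(d,\ell^2)^{1-n}$ changes the kernel by $O(\ell)$ in $L^1(dy)$. Call the new kernel $q(y)$.

For a unit tensor $e$ at $x$, the field $F(y)=q(y)P_{x\to y}e$ is supported in $\bar B(x,\ell)$, the closed ball of radius $\ell$. It satisfies $\operatorname{Lip}F+\|F\|_\infty\le C\ell^{-2n-1}$. By symmetry of the smoothing operator,
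$$\Big|\int_X\langle B,F\rangle\Big|=\Big|\int_X\langle R,F-F^\varepsilon\rangle\Big|\le C\varepsilon\,\ell^{-2n-1}\ell^{n}=C\ell .$$
This proves the claim, and hence $\|\bar B\|_{L^2(m)}\le C\ell^{1/2}$. Finally,
$$\|B\|_{\gamma_v[0,1]}\le C\ell+\ell\sum_{0\le i<1/\ell}|\bar B(\varphi_{i\ell}v)|.$$
Integrating gives the bound $C\ell^{1/2}=C\varepsilon^{3\kappa}$. ∎

Put $R_j=R^{e^{-j}}$ and $W_j=R_{j+1}-R_j$ for $j\ge1$. If two segments $I,I'$ of length $l\ge1$ are pointwise $\delta$-close, then
$$\|W_j\|_I\le\|W_j\|_{I'}+Cl^2e^j\delta.\tag{3.1}$$

Given $o\in X$ and $L\in\mathbb N$, call a complete geodesic **$j$-rough** if its intersection $I$ with the ball $B(o,3Lj)$ satisfies $\|W_j\|_I>e^{-\kappa j}$.

**Corollary 2.** *For almost every $o\in X$ and all $L,D\in\mathbb N$, there is $C$ such that for all $j$,*
$$\sigma_o\{v:\gamma_v\text{ is $j$-rough}\}\le Ce^{-\kappa j},\qquad \lambda\{\gamma\text{ $j$-rough}:d(o,\gamma)\le D\}\le Ce^{-\kappa j}.$$

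*Proof.* For $L'\in\mathbb N$, let $E_j=\{v:\|W_j\|_{\gamma_v[-L'j,L'j]}>e^{-\kappa j}\}\subset SM$. Lemma 1, invariance of $m$ and Markov's inequality give $m(E_j)\le Cje^{-2\kappa j}$. Hence $\sum_je^{\kappa j}\sigma_o(E_j)$ is integrable over $o\in M$, and so is finite almost everywhere. Taking $L'=3L$ proves the first bound.

For the second, take $L'=3L+D+1$. Each geodesic in question contributes a unit time interval of vectors in the lift of $E_j$, based within $D+1$ of $o$. This ball projects to $M$ with bounded multiplicity. ∎

## 4. Two distortion estimates

Consider two geodesics, with matrices $K_i,A_i,U_i$ as in §2, and let $V=U_1-U_2$. By (2.1), $\|V\|\le\Lambda$ and $V(0+)=0$. The Riccati equations give
$$V'+U_1V+VU_2=-(K_1-K_2).$$
Equivalently, $(A_1^{\mathsf T}VA_2)'=-A_1^{\mathsf T}(K_1-K_2)A_2$. With $\Phi_i(r,s)=A_i(r)A_i(s)^{-1}$, we obtain
$$V(s)=-\int_0^s\Phi_1^{\mathsf T}(K_1-K_2)(r)\,\Phi_2\,dr,\qquad \log\frac{\det A_1(T)}{\det A_2(T)}=\int_0^T\operatorname{tr}V\,ds.\tag{4.1}$$

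**Lemma 3.** *Let $\gamma_1,\gamma_2:[0,T]\to X$, $T\ge1$, be geodesics with $\gamma_1(T)=\gamma_2(T)=p$ and $d(\gamma_1(t),\gamma_2(t))\le De^{-ct}$. Put*
$$\Delta=|\log J(\gamma_1(0),p)-\log J(\gamma_2(0),p)|.$$
*The following hold with $C=C(n,\Lambda,c,D)$.*

(a) $\displaystyle\Delta\le CT^{2/3}\Big(1+\int_0^T|R(\gamma_1(t))-PR(\gamma_2(t))|\,dt\Big)^{1/3}$.

(b) *If $L\ge2/c$ and $\|W_j\|_{\gamma_i[0,\min(T,Lj)]}\le Ne^{-\kappa j}$ for $i=1,2$ and all $j\ge1$, then $\Delta\le C(1+N)$.*

*Proof.* Choose parallel orthonormal frames along the $\gamma_i$ that contain the velocities and differ at $p$ by $O(e^{-cT})$. By §2, they differ at time $t$ by $O(e^{-ct})$. We use (4.1) with $s=T-t$.

(a) We have
$$\tfrac12(\operatorname{tr}V^2)'=-\operatorname{tr}\big(V^2(U_1+U_2)\big)-\operatorname{tr}\big(V(K_1-K_2)\big).$$
Since $U_i\ge0$, we have $U_1+U_2\ge\pm V$. Computing in an eigenbasis of $V$ gives $\operatorname{tr}(V^2(U_1+U_2))\ge\|V\|^3$. Integration yields
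$$\int_0^T\|V\|^3\le C\int_0^T\|K_1-K_2\|.$$
At time $t$, $\|K_1-K_2\|\le C|R(\gamma_1(t))-PR(\gamma_2(t))|+Ce^{-ct}$. Hölder's inequality now proves (a).

(b) Let $I\subset[k,k+1]\cap[0,T]$ be an interval of times $t$, and put $j=\lceil c(k+1)/2\rceil$. Then $k+1\le Lj$. Since $R-R_j=\sum_{j'\ge j}W_{j'}$, the hypothesis gives $\|R-R_j\|_{\gamma_i(I)}\le CNe^{-\kappa j}$. As $R_j$ is $Ce^j$-Lipschitz,
$$\Big\|\int_I(K_1-K_2)\Big\|\le CNe^{-\kappa j}+Ce^{j-ck}\le C(1+N)e^{-\kappa ck/2}.$$
For $s\ge1$, (2.1) gives $\|\Phi_i\|\le1$ and $\|\partial_r\Phi_i\|=\|U_i(r)\Phi_i\|\le1+\Lambda$. Integrate by parts in (4.1) on each unit interval. At time $t\le T-1$ we get
$$\|V\|\le C(1+N)\sum_{k\ge\lfloor t\rfloor}e^{-\kappa ck/2}.$$
This is integrable in $t$, and $\|V\|\le\Lambda$ on the last unit interval. ∎

## 5. Typical boundary points

In pinched negative curvature, the two lemmas of this section are standard and hold for all vectors and all pairs of distinct boundary points.

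For $\ell\ge1$, let $\iota_\ell(v)$ be the minimum of the index form
$$\int_{-\ell}^{\ell}\big(|Y'|^2-\langle R(Y,\dot\gamma_v)\dot\gamma_v,Y\rangle\big)\,dt$$
over perpendicular $H^1$ fields with $|Y(0)|=1$. The integrand is nonnegative. The function $\iota_\ell$ is continuous in $v$ and nondecreasing in $\ell$. A vector $v$ is regular exactly when $\iota_\ell(v)>0$ for some $\ell$.

Call $v\in SX$ **typical** if, for every $\epsilon>0$, its forward orbit in $SM$ lies in some compact subset of $\mathrm{Reg}$ for a set of times of lower density at least $1-\epsilon$. Typical vectors are regular. Birkhoff's theorem, applied to a compact exhaustion of $\mathrm{Reg}$, shows that almost every regular vector is typical.

**Lemma 4.** *Let $v$ be typical and $r>0$. There are $c,C>0$ with the following property. Suppose that $d(x,\gamma_v(0))\le r$ and $T\ge r+1$. Let $\gamma$ be the complete geodesic running from $x$ to $\gamma_v(T)$, parametrized so that $\gamma(T)=\gamma_v(T)$. Then*
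$$d(\gamma(t),\gamma_v(t))\le Ce^{-ct}\qquad(0\le t\le T).$$
*The same estimate holds for all $t\ge0$ for the geodesic from $x$ to $v^+$, suitably parametrized.*

*Proof.* Put $p=\gamma_v(T)$. Let $l(t)$ be the length of the radial projection of $[\gamma_v(0),x]$ to the sphere of radius $T-t$ about $p$. By (2.1), $l(0)\le C$. The tangent vectors of these curves are perpendicular Jacobi fields $Y$ with $Y(T)=0$, so $l$ is nonincreasing.

Choose a compact $Q\subset\mathrm{Reg}$ that the orbit of $v$ visits with positive lower density. There are $\ell,a,r_0>0$ such that $\iota_\ell(\dot\gamma_1(t))\ge a$ whenever $\varphi_tv\in Q$ and $\gamma_1$ is $r_0$-close to $\gamma_v$ on $[t-1,t]$.

Consider such a time $t\in[\ell+1,T-\ell]$, and a field $Y$ as above along such a geodesic. For $t'\le t-\ell$, the quantity $-\frac12(|Y|^2)'(t')$ is the index form of $Y$ on $[t',T]$. It is therefore at least $a|Y(t)|^2$, and so
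$$|Y(t-\ell-1)|^2\ge(1+2a)|Y(t)|^2.$$
Apply this along the initial arc whose length at time $t-\ell-1$ is $\min(r_0,l(t-\ell-1))$. We get
$$l(t)\le l(t-\ell-1)-\big(1-(1+2a)^{-1/2}\big)\min\big(r_0,l(t-\ell-1)\big).$$
The number of $(\ell+1)$-separated visits to $Q$ grows linearly, so $l(t)\le Ce^{-ct}$. The last assertion follows by letting $T\to\infty$. ∎

Consequently, every vector asymptotic to a typical vector is typical. Define the Borel sets
$$\partial_*X=\{v^+:v\text{ typical}\},\qquad\Omega=\{(\eta,\xi)\in(\partial_*X)^2:\eta\ne\xi\}.$$

**Lemma 5.** *Each $(\eta,\xi)\in\Omega$ is joined by a unique geodesic, and this geodesic is regular. If $p_i\to\eta$ and $q_i\to\xi$ in $\bar X=X\cup\partial X$, then the geodesics from $p_i$ to $q_i$ converge to it.*

*Proof.* Take a typical $v$ with $v^+=\xi$. In a triangle with one ideal vertex, the two finite angles sum to at most $\pi$, with equality only if the triangle is flat [BH, II.9.3]. Hence $\angle_{\gamma_v(t)}(\xi,\eta)$ is nondecreasing, with limit $\vartheta\in(0,\pi]$.

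Choose $t_k\to\infty$ and $g_k\in\Gamma$ such that $g_k\varphi_{t_k}v\to u\in\mathrm{Reg}$ and $g_k\eta\to\eta'$. Then $\angle_{\gamma_u(t)}(u^+,\eta')=\vartheta$ for all $t$. If $\vartheta<\pi$, every segment of $\gamma_u$ bounds a flat half-strip, contradicting regularity. Thus $\eta'=u^-$.

Since $\gamma_u$ bounds no flat strip, [Bal, Lemma III.3.1] gives neighborhoods $O^\pm\subset\bar X$ of $u^\pm$ with the following property. Every point of $O^-$ is joined to every point of $O^+$, and every such geodesic passes within distance $1$ of $\gamma_u(0)$.

For large $k$, the sets $g_k^{-1}O^-$ and $g_k^{-1}O^+$ are neighborhoods of $\eta$ and $\xi$. So the geodesics from $p_i$ to $q_i$ form a precompact family, and their limits join $\eta$ to $\xi$. Any such limit is asymptotic to $v$, hence regular, hence unique by the flat strip theorem. ∎

We regard $\Omega$ as a set of geodesics. It contains $\lambda$-almost every regular geodesic.

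## 6. Product structure: proof of Theorem B(1)

Fix $o$ as in Corollary 2. We must show that
$$\nu_1=(\mu_o\times\mu_o)|_\Omega\qquad\text{and}\qquad\nu_2=\lambda|_\Omega$$
are equivalent.

For $T\in\mathbb N$, consider pairs $(p,q)$ of distinct points on the sphere $S(o,T)$. We think of them as triangles $opq$. This space carries two measures:

- $\nu_{1,T}$, the radial image of $\sigma_o\times\sigma_o$;
- $\nu_{2,T}$, the distribution under $\lambda$ of the points where geodesics enter and leave $B(o,T)$.

Let $\vartheta_p,\vartheta_q$ be the angles of the triangle at $p,q$. Santaló's formula is $d\lambda=\cos\vartheta_p\,dp\,d\sigma_p$, and $d\sigma_p=\cos\vartheta_q\,dq/J(p,q)$. By (2.2), for any interior point $z$ of $[p,q]$,
$$\rho_T:=\frac{d\nu_{2,T}}{d\nu_{1,T}}=\frac{\cos\vartheta_p\cos\vartheta_q}{\det(U_p(z)+U_q(z))}\cdot\frac{J(o,p)}{J(z,p)}\cdot\frac{J(o,q)}{J(z,q)}.\tag{6.1}$$

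Fix $i\in\{1,2\}$ and let $i'$ be the other index. We prove $\nu_i\ll\nu_{i'}$. For $\omega=(\eta,\xi)\in\Omega$ and large $T$, define $\pi_T\omega=(p_T,q_T)$ as follows.

- If $i=1$, take the points of $S(o,T)$ on the rays from $o$ to $\eta$ and $\xi$.
- If $i=2$, take the points where the geodesic $\omega$ meets $S(o,T)$.

In both cases $(\pi_T)_*\nu_i\le\nu_{i,T}$, and $\pi_T\omega\to\omega$ in $\bar X^2$.

### Step 1. The density is subexponential

By Lemma 5, the lines $p_Tq_T$ converge to the regular geodesic $\omega$. Apply Lemma 4 to the two rays from $o$ if $i=1$, and to the two halves of $\omega$ if $i=2$. We find $c,D>0$, depending on $\omega$, such that for all $T\ge D$:

> $(*)$ The two sides meeting at $p_T$, extended and parametrized to arrive there at time $T$, are $De^{-ct}$-close at each time $t\in[0,T]$. The same holds at $q_T$.

Call these four parametrized segments the *legs* of the triangle. Let $\Delta_p,\Delta_q$ be the quantities of Lemma 3 for the two pairs of legs.

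In (6.1), take $z$ nearest to $o$. The cosines tend to $1$. The determinant is bounded above by (2.1). It is also bounded below. Indeed, for a unit normal vector $e$, the number $\langle(U_p+U_q)e,e\rangle$ is the index form of the broken Jacobi field with values $0,e,0$ at $p,z,q$. This is at least $\iota_\ell$ of the tangent vector at $z$, and these tangent vectors converge to a regular vector.

Moving $z$ a bounded distance along the line changes $\log J(z,p)$ and $\log J(z,q)$ by $O(1)$. Thus, for each fixed $\omega$,
$$|\log\rho_T(\pi_T\omega)|\le\Delta_p+\Delta_q+O(1).\tag{6.2}$$

In each pair, one leg follows a fixed typical ray, up to a bounded shift of time. The tensor $R$ is bounded, and it is uniformly continuous over compact subsets of $M$. By $(*)$ and typicality, the integral in Lemma 3(a) is $o(T)$. Hence
$$\log\rho_T(\pi_T\omega)=o(T)\qquad\text{for every }\omega\in\Omega.\tag{6.3}$$

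### Step 2. The density is bounded almost everywhere

For $L,D\in\mathbb N$, let $Z$ be the set of $\omega\in\Omega$ such that, for all $T\ge D$, property $(*)$ holds with $c=2/L$ and
$$|\log\rho_T(\pi_T\omega)|\le D+\frac{\kappa T}{6L}.$$
By Step 1, these countably many sets cover $\Omega$. Fix one of them and put $T_j=3Lj$. Call a triangle $j$-rough if one of the three complete geodesics containing its sides is $j$-rough.

For $D\le T\le T_j$, the measure $(\pi_T)_*(\nu_i|_Z)$ is at most $e^{D+\kappa j/2}$ times **each** of $\nu_{1,T}$ and $\nu_{2,T}$. Corollary 2 controls roughness of the two sides through $o$ under $\nu_{1,T}$. It controls roughness of the third side, whose line passes within $D$ of $o$, under $\nu_{2,T}$. Therefore
$$\nu_i\{\omega\in Z:\pi_T\omega\text{ is $j$-rough}\}\le Ce^{-\kappa j/2}\qquad(D\le T\le T_j).$$
Sum over $T$ and $j$. By Borel–Cantelli, for $\nu_i$-almost every $\omega\in Z$ and all large $j$, none of the triangles $\pi_T\omega$ with $D\le T\le T_j$ is $j$-rough. Fix such an $\omega$.

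We claim that there is $N$ such that every leg $\gamma$ of every triangle $\pi_T\omega$, $T\ge D$, satisfies
$$\|W_j\|_{\gamma[0,\min(T,Lj)]}\le Ne^{-\kappa j}\qquad\text{for all }j.\tag{6.4}$$
The trivial bound $CLj$ handles any finite set of $j$, so assume that $j$ is large. The segment in (6.4) lies in $B(o,2Lj)$. The claim for $T\le T_j$ follows at once.

Let $T>T_j$. Then $\gamma[0,Lj]$ lies within $Ce^{-cT_j}=Ce^{-6j}$ of the corresponding line of the triangle $\pi_{T_j}\omega$, for the following reasons.

- If $i=1$, the lines through $o$ are unchanged. By $(*)$, the line $p_Tq_T$ passes within $De^{-cT_j}$ of both $p_{T_j}$ and $q_{T_j}$. Convexity gives the assertion.
- If $i=2$, the third line is unchanged. By $(*)$, the sides $[o,p_T]$ and $[o,q_T]$ pass within $Ce^{-cT_j}$ of $p_{T_j}$ and $q_{T_j}$, respectively. Convexity again gives the assertion.

Since $\pi_{T_j}\omega$ is not $j$-rough, (3.1) bounds the left side of (6.4) by $e^{-\kappa j}+Cj^2e^{-5j}$. This proves the claim.

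Lemma 3(b) and (6.2) now give
$$\sup_{T\ge D}|\log\rho_T(\pi_T\omega)|<\infty\qquad\text{for $\nu_i$-almost every }\omega\in Z.\tag{6.5}$$

### Step 3. Passage to the limit

Let $Z_N\subset Z$ be the set where the supremum in (6.5) is at most $N$. For continuous $f\ge0$ on $\bar X^2$,
$$\int_{Z_N}f\circ\pi_T\,d\nu_i\le e^N\int_{\{d(o,[p,q])\le D\}}f\,d\nu_{i',T}.$$
Letting $T\to\infty$ gives $\nu_i|_{Z_N}\le e^N\bar\nu$ for the following finite measure $\bar\nu$. If $i'=1$, it is $\mu_o\times\mu_o$. If $i'=2$, it is the endpoint distribution of $\lambda$ restricted to geodesics within distance $D$ of $o$.

By the uniqueness in Lemma 5, $\bar\nu|_\Omega\le\nu_{i'}$ in both cases. Countably many sets $Z_N$ cover $\nu_i$-almost all of $\Omega$. Hence $\nu_i\ll\nu_{i'}$. ∎

When $\sec<0$, Fubini's theorem shows that $\partial_*X$ has full $\mu_o$-measure for almost every $o$. In that case almost all visual measures are therefore mutually equivalent.

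## 7. Mixing and the Bernoulli property: proof of Theorem B(2)

We follow the approaches of Babillot [Bab] and Ornstein–Weiss [OW]. In this section $m$ is restricted to $\mathrm{Reg}$ and normalized, and $\mu$ is $\mu_o|_{\partial_*X}$ normalized.

Let $b_\xi$ be the Busemann function with $b_\xi(o)=0$. For $(\eta,\xi)\in\Omega$, the convex function $b_\eta+b_\xi$ attains its minimum along the geodesic from $\eta$ to $\xi$. Call this minimum $-h(\eta,\xi)$. By Lemma 5, $h$ is continuous on $\Omega$.

Use the coordinates $(\eta,\xi,s)=(v^-,v^+,-b_{v^+}(\gamma_v(0)))$. The flow translates $s$, and by §6,
$$m\sim\mu\times\mu\times ds.$$
By Lemma 4, vectors with the same $(\xi,s)$ approach each other exponentially in forward time. Vectors with the same $(\eta,s-h(\eta,\xi))$ do so in backward time.

### Mixing

We use Coudène's theorem [Co]. For an invertible probability-preserving Borel map $S$ of a metric space, every weak $L^2$ accumulation point of $f\circ S^k$ is, off a null set, constant on forward asymptotic classes and on backward asymptotic classes.

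Take $S=\varphi_1$ and $f$ bounded, and let $F$ be such an accumulation point. It suffices to show that $F$ is constant. By the product structure,
$$F(\eta,\xi,s)=F^+(\xi,s)=F^-(\eta,s-h(\eta,\xi))\quad\text{almost everywhere}.$$
After convolving in time, we may assume that $F^\pm$ are continuous in $s$. The identity then holds for almost every $(\eta,\xi)$ and all $s$. By Fubini's theorem, almost all the functions $F^+(\xi,\cdot)$ are translates of a single function. If that function is constant, we are done.

Otherwise its group $G$ of periods is discrete. Using the identity four times shows that
$$h(\eta,\xi')+h(\eta',\xi)-h(\eta,\xi)-h(\eta',\xi')\in G\tag{7.1}$$
for almost every quadruple. By continuity, (7.1) holds for all quadruples of distinct points in $\partial_*X\cap\operatorname{supp}\mu$.

For some $x$, a positive-measure set of vectors in $S_xX$ has both endpoints in this set. Choose such vectors $v'\to v$ with $v'\ne v$. Let their endpoints be $(\eta',\xi')$ and $(\eta,\xi)$. The expression in (7.1) tends to $0$.

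On the other hand, the gradients of $b_\eta+b_{\xi'}$ and $b_{\eta'}+b_\xi$ at $x$ are $\pm(v-v')\neq0$. Hence
$$h(\eta,\xi')+h(\eta',\xi)>-(b_\eta+b_\xi+b_{\eta'}+b_{\xi'})(x)=h(\eta,\xi)+h(\eta',\xi').$$
So the expression is strictly positive, contradicting discreteness of $G$. Thus $S$, and hence the flow, is mixing.

### The Bernoulli property

Let $\mathcal P$ be a partition of $SM$ generated by finitely many small coordinate balls. The $r$-neighborhood of its boundary has measure $O(r)$. An increasing sequence of such partitions generates the Borel sets.

By Ornstein's theorems [Or, OW], it suffices to show that each process $(S,\mathcal P)$ is very weak Bernoulli. This means that
$$\mathbb E\,\bar d_N\big(m(\cdot\mid\text{past}),m\big)\to0,$$
where $\bar d_N$ is the least expected proportion of disagreements between the $\mathcal P$-names at times $1,\dots,N$, over all couplings.

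Lift $SM$ to a Borel fundamental domain, and call the level sets of $(\eta,s-h)$ in it *plaques*. For the conditional measure on almost every plaque, the law of $\xi$ is absolutely continuous with respect to $\mu$.

By Borel–Cantelli, almost every $v$ satisfies $d(S^{-k}v,\partial\mathcal P)>k^{-2}$ for large $k$. The past name of any point in the plaque of $v$ then differs from that of $v$ in finitely many places. So almost every plaque contains only countably many past names. Let $\nu$ be a conditional measure of $m$ given both the plaque and the past name. For almost every such $\nu$, the law of $\xi$ is therefore still absolutely continuous with respect to $\mu$.

Fix $\epsilon>0$. Sample $v=(\eta,\xi,s)$ from $\nu$. Independently sample $\eta'$ from $\mu$ and $u$ uniformly from $[-\epsilon,\epsilon]$. Let $\nu'$ be the law of the projection of $v'=(\eta',\xi,s+u)$ to $SM$. Then
$$\nu'\ll m,\qquad\limsup_{k\to\infty} d(S^kv,S^kv')\le\epsilon.\tag{7.2}$$

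Mixing gives $S^k_*\nu'\to m$ weakly. Since $\epsilon$ is arbitrary, also $S^k_*\nu\to m$ weakly. Cylinder sets $A$ have null boundary, so $m(S^{-k}A\mid\text{past})\to m(A)$ in $L^1$. The past tail of the process is thus trivial. So is its future tail, since the two tails of a finite-state stationary process agree modulo null sets.

Because $\nu'\ll m$, reverse martingale convergence now shows that the laws of the names after time $k$, under $\nu'$ and under $m$, approach each other in total variation. Hence $\bar d_N(\nu',m)\to0$.

By (7.2) and the ergodic theorem for $v'$, we have $\limsup_N\bar d_N(\nu,\nu')\le C\epsilon$. Thus $\bar d_N(\nu,m)\to0$ for almost every $\nu$. Bounded convergence and convexity of $\bar d_N$ give the very weak Bernoulli property.

The same proof applies to every $\varphi_t$ with $t>0$. This proves Theorems B and A. ∎

## 8. Exponential mixing: proof of Theorem C

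We now assume the hypotheses of Theorem C. We shall continue the Laplace transform of the correlation function across the imaginary axis.

### 8.1. Geometric estimates

Write vectors as $(x,\xi)\in X\times\partial X$, so that $dm=dx\,d\mu_x(\xi)$. Put $\beta_\xi(x,y)=b_\xi(x)-b_\xi(y)$. Let $d_x(\xi,\xi')=e^{-(\xi|\xi')_x}\le1$ be the visual metric [Bo]. The definition and comparison geometry give
$$d_x(\xi,\xi')=e^{-(\beta_\xi(x,y)+\beta_{\xi'}(x,y))/2}\,d_y(\xi,\xi'),\tag{8.1}$$
$$d_x(\xi,\xi')\le C\angle_x(\xi,\xi')^{1/\Lambda},\qquad d\big(\varphi_t(x,\xi),\varphi_t(x,\xi')\big)\le Ce^td_x(\xi,\xi')\quad(t\ge0).\tag{8.2}$$
Vectors $(x,\xi)$ and $(y,\xi)$ at bounded distance, with $\beta_\xi(x,y)=0$, approach each other at rate $O(e^{-t})$.

In this subsection $\alpha\in(0,\theta]$ is decreased finitely many times. After that it is fixed. Let $U(x,\xi)=\operatorname{Hess}b_\xi(x)$ and $\psi=\operatorname{tr}U$. We need three classical facts, whose proofs we recall.

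**(i)** *$U$ is uniformly $\alpha$-Hölder, and $1\le U(v)\le\Lambda$ on $v^\perp$. If $v\in S_xX$ points to $p$ and $d(x,p)\ge1$, then $\|U_p(x)-U(v)\|\le Ce^{-2d(x,p)}$.*

Indeed, now $\|\Phi_i(r,s)\|\le e^{r-s}$. For vectors at distance $\delta$, formula (4.1) bounds the difference of the Hessians by
$$C\int_0^\infty e^{-2t}\min\big(1,(\delta e^{Ct})^{\alpha_0}\big)\,dt\le C\delta^\alpha,$$
where $\alpha_0$ is the Hölder exponent of $R$. The last estimate in (i) holds because $A_1^{\mathsf T}VA_2$ is constant for two Riccati solutions along the same geodesic.

**(ii)** *For $T\ge1$, $J(\gamma_v(0),\gamma_v(T))\asymp\exp\int_0^T\psi(\varphi_tv)\,dt$.* This follows by integrating (i).

**(iii)** *The derivative $\mathsf p(x,y,\xi)=\frac{d\mu_x}{d\mu_y}(\xi)$ is the continuous function*
$$\mathsf p(x,y,\xi)=\exp\lim_{T\to\infty}\Big(\int_0^T\psi(\varphi_t(y,\xi))\,dt-\int_0^{T+\beta_\xi(x,y)}\psi(\varphi_t(x,\xi))\,dt\Big).$$

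To see this, project $\sigma_x$ and $\sigma_y$ to a large sphere about $y$. At a point $q$ of the sphere, the ratio of their densities is $(1+o(1))J(y,q)/J(x,q)$. In (4.1), $V=O(e^{-\alpha t})$ at distance $t$ from $y$, uniformly in $q$. With (i), this gives uniform convergence of the ratio to the stated limit.

For $s\ge3$, put
$$O(x,y)=\{\xi:d(\gamma_{x,\xi}(s),y)\le1\},\qquad a(x,y,\xi)=J(x,y)\,\mathsf p(x,y,\xi).$$
Let $\xi_{xy}$ be the endpoint of the ray from $x$ through $y$. If $\xi\in O(x,y)$, then $d(x,y)$ and $\beta_\xi(x,y)$ lie in $[s-1,s+1]$. By (8.1),
$$d_x(\xi,\xi_{xy})\le e^{1-s}.\tag{8.3}$$

**Lemma 6.** *There are $c_0,C>0$, independent of $s$, with the following property. If $\xi\in O(x,y)$ and $\delta:=d_y(\xi,\xi')\le c_0$, then*
$$d_x(\xi,\xi')\le Ce^{-s}\delta,\qquad d\big(\gamma_{x,\xi}(s),\gamma_{x,\xi'}(s)\big)+|\beta_\xi(x,y)-\beta_{\xi'}(x,y)|\le C\delta,$$
$$a(x,y,\xi)\le C,\qquad|a(x,y,\xi)-a(x,y,\xi')|\le C\delta^\alpha.$$

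*Proof.* We have $(x|\xi)_y\le1$. For small $c_0$, Gromov's inequality gives $(x|\xi')_y\le C$, and so $\beta_{\xi'}(x,y)\ge s-C$. The first estimate follows from (8.1). By (8.2), the orbits of $(x,\xi)$ and $(x,\xi')$ are then $Ce^{t-s}\delta$-close for $0\le t\le s$.

With $p=\gamma_{x,\xi}(s)$, we have
$$\beta_\xi(x,y)=s+\beta_\xi(p,y),\qquad\mathsf p(x,y,\xi)=e^{-\int_0^s\psi(\varphi_t(x,\xi))dt}\,\mathsf p(p,y,\xi).$$
The estimate for $\beta$ follows, since $|\nabla b_\xi-\nabla b_{\xi'}|\le C\delta$ on $[p,y]$.

Replacing $\xi$ by $\xi'$ changes the integral by $O(\delta^\alpha)$. By (ii), (8.2) and (8.3), the integral equals $\log J(x,y)+O(1)$.

Finally, $\log\mathsf p(p,y,\xi)$ is bounded and uniformly Hölder in $(p,\xi)$ when $d(p,y)$ is bounded. Indeed, truncating the limit in (iii) at time $T$ costs $O(e^{-\alpha T})$. A perturbation of size $\delta$ changes the truncated expression by $O(e^{CT}\delta^\alpha)$. Take $T$ to be a small multiple of $\log(1/\delta)$ and decrease $\alpha$. ∎

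### 8.2. The transfer operator

Let $\tilde k_r(p,\cdot)$ be the kernel $k_r(p,\cdot)$ of §3, normalized to have integral one. For $s\ge3$, $0<r\le1$ and $z\in\mathbb C$, define
$$\mathcal L_z^{s,r}f(y,\xi)=\int_X\tilde k_r(\gamma_{x,\xi}(s),y)\,e^{-z\beta_\xi(x,y)}\,\mathsf p(x,y,\xi)\,f(x,\xi)\,dx .$$
This operator flows mass for time $s$ and then moves its base point while keeping $\xi$ fixed. It preserves $\Gamma$-invariance. In polar coordinates $x=\gamma_u(t)$ with $u\in S_yX$, we have $\mathsf p\,dx=a\,dt\,d\sigma_y(u)$.

Let $|f|_0(x)=\sup_\xi|f(x,\xi)|$, and let $|f|_\alpha(x)$ be the $\alpha$-Hölder seminorm of $f(x,\cdot)$ for $d_x$. Let $\mathcal B$ be the Banach space of measurable $\Gamma$-invariant functions for which both lie in $L^2(M)$. We use the equivalent norms
$$\|f\|_{(z)}=\big\||f|_0\big\|_{L^2(M)}+(1+|z|)^{-1}\big\||f|_\alpha\big\|_{L^2(M)}.$$
By (8.2) and finiteness of the volume, $\|f\|_{(z)}\le C\|f\|_\theta$.

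Regard functions on $M$ as functions on $SM$, and put
$$\mathcal N_sF(y)=\int_{s-1}^{s+1}\int_{S_yM}F(\varphi_{-t}w)\,d\sigma_y(w)\,dt .$$
Cauchy–Schwarz and invariance of $m$ give $\|\mathcal N_sF\|_{L^2(M)}\le C\|F\|_{L^2(SM)}$, uniformly in $s$.

Set $E=\exp(-s\operatorname{Re}z+|\operatorname{Re}z|)$, which bounds $|e^{-z\beta}|$ on the support of the kernel. We have the pointwise inequality
$$|\mathcal L_z^{s,r}f|_0+\frac{|\mathcal L_z^{s,r}f|_\alpha}{1+|z|}\le CEr^{-n-1}\,\mathcal N_s\big(|f|+e^{-\alpha s}|f|_\alpha\big).\tag{8.4}$$
Indeed, on the support of the kernel, (8.3) gives
$$|f(x,\xi)|\le|f(x,\xi_{xy})|+Ce^{-\alpha s}|f|_\alpha(x),$$
and $(x,\xi_{xy})=\varphi_{-t}(-u)$. This proves the supremum bound, and with it the Hölder bound when $d_y(\xi,\xi')>c_0$. For closer pairs, apply Lemma 6 to each factor, using that $\tilde k_r$ is $Cr^{-n-1}$-Lipschitz.

Expanding the exponential shows in the same way that $z\mapsto\mathcal L_z^{s,r}$ is an entire family of bounded operators on $\mathcal B$.

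### 8.3. A renewal identity

Fix $g$ with $\|g\|_\theta\le1$ and $\int g\,dm=0$. For $\operatorname{Re}z>0$, put
$$G_z=\int_0^\infty e^{-zt}g\circ\varphi_t\,dt,\qquad \mathcal I_z(f)=\int_{SM}fG_z\,dm.$$
Write $\beta=\beta_\xi(x,y)$. Unfolding over $\Gamma\backslash(X\times X\times\partial X)$ and using $\mathsf p\,d\mu_y=d\mu_x$ gives
$$\mathcal I_z(f-\mathcal L_z^{s,r}f)=\int_{SM}f(x,\xi)\int_X\tilde k_r(\gamma_{x,\xi}(s),y)\big[G_z(x,\xi)-e^{-z\beta}G_z(y,\xi)\big]dy\,dm .$$
The bracket equals
$$\int_0^\beta e^{-zt}g(\varphi_t(x,\xi))\,dt+e^{-z\beta}\int_0^\infty e^{-zt}\big[g(\varphi_{t+\beta}(x,\xi))-g(\varphi_t(y,\xi))\big]dt.$$
The last difference is $O(e^{-\theta t})$. Hence the functional $\mathcal E_z=\mathcal I_z\circ(1-\mathcal L_z^{s,r})$ extends holomorphically to $\operatorname{Re}z>-\theta/2$. There it satisfies $|\mathcal E_z(f)|\le Ce^{2s}\|f\|_{L^1}$.

Let $\mathcal L_1,\mathcal L_2$ be two such operators, with functionals $\mathcal E_1,\mathcal E_2$. Then
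$$\mathcal I_z=(\mathcal E_2+\mathcal E_1\mathcal L_2)(1-\mathcal L_1\mathcal L_2)^{-1}\tag{8.5}$$
wherever $\operatorname{Re}z>0$ and the inverse exists. We use the right side to continue $\mathcal I_z$.

### 8.4. High frequencies

**Lemma 7.** *There is $c_1\in(0,1)$ with the following property. Let $\tau$ be large, $\tau\le|\operatorname{Im}z|\le2\tau$, $|\operatorname{Re}z|\le1$, $s\ge\log\tau$, and $r=\tau^{-1/(2+\alpha/2)}$. Then*
$$\|\mathcal L_z^{s,r}f\|_{L^2(SM)}\le CE\tau^{-c_1}\|F\|_{L^2(M)},\qquad F=|f|_0+e^{-\alpha s}|f|_\alpha.$$

*Proof.* Fix $y$. Cover $S_yX$ by the $r$-balls about the points of a maximal $r$-separated set. Let $w$ lie in the ball about $w_0$, and let $\xi,\xi_0$ be the forward endpoints of $w,w_0$. For $x=\gamma_u(t)$, put
$$p=\gamma_{x,\xi}(s),\qquad H=d(x,\cdot)+b_\xi.$$
Then $\nabla H(p)=0$, $H(p)=b_\xi(x)$, and $\nabla H(y)=-(u+w)$.

The Hessian of $H$ is bounded near $y$. So the kernel vanishes unless
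$$|t-s|\le r,\qquad|u+w_0|\le C_1r.\tag{8.6}$$
Conversely, throughout the range (8.6), the angle at $y$ between $x$ and $\xi$ is $\pi-O(r)$. CAT($-1$) comparison then gives $p=\exp_ye$ with $|e|\le Cr$. In particular $\xi\in O(x,y)$, and likewise $\xi_0\in O(x,y)$.

Let primes denote orthogonal projection to $w_0^\perp$, and put $\zeta=u'+w'$. Let $Q=U(w_0)+U(-w_0)$, so that $2\le Q\le2\Lambda$ on $w_0^\perp$ and $Qw_0=0$. By (i), $\operatorname{Hess}H=Q+O(r^\alpha)$ along $[y,p]$. Taylor's formula gives
$$e'=Q^{-1}\zeta+O(r^{1+\alpha}),\qquad\langle e,w_0\rangle=s-t+O(r^2),$$
$$\beta_\xi(x,y)=t-\big(H(y)-H(p)\big)=t-\tfrac12\langle Q^{-1}\zeta,\zeta\rangle+O(r^{2+\alpha}).$$
Note that $\tau r^{2+\alpha}=r^{\alpha/2}$.

By (8.2) and Lemma 6, replacing $\xi$ by $\xi_0$ in $a(x,y,\xi)f(x,\xi)$ costs $O(r^{\alpha/\Lambda}F(x))$. So, in the range (8.6), the integrand with respect to $dt\,d\sigma_y(u)$ is
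$$r^{-1}e^{-zt}\,\Psi_t(u'+w')\,a(x,y,\xi_0)f(x,\xi_0)+O\big(Er^{-n}r^{\alpha/(2\Lambda)}F(x)\big),$$
where
$$\Psi_t(\zeta)=r^{1-n}\chi\Big(\frac{Q^{-1}\zeta+(s-t)w_0}{r}\Big)\exp\Big(\tfrac i2\operatorname{Im}z\,\langle Q^{-1}\zeta,\zeta\rangle\Big).$$

For fixed $t$, the main term is a convolution on $w_0^\perp\cong\mathbb R^{n-1}$, up to a reflection. It is applied to a function of $u'$ alone, into which we absorb the bounded density $d\sigma_y/du'$.

The Fourier transform of the complex Gaussian has constant modulus $O(\tau^{-(n-1)/2})$. The Fourier transform of its amplitude has $L^1$ norm $O(r^{1-n})$. Hence
$$\|\widehat\Psi_t\|_\infty\le C(\tau r^2)^{-(n-1)/2}\le Cr^{\alpha/4}.$$

Use Plancherel's theorem for the main term and Cauchy–Schwarz for the error. The caps in (8.6) have bounded overlap as $w_0$ varies. Summing over them and then integrating in $t$ gives
$$\|\mathcal L_z^{s,r}f(y,\cdot)\|_{L^2(\sigma_y)}\le CEr^{\alpha/(4\Lambda)}\,\frac1r\int_{s-r}^{s+r}\Big(\int F(\gamma_u(t))^2d\sigma_y(u)\Big)^{1/2}dt .$$
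Take the $L^2$ norm in $y$, and use Minkowski's inequality and invariance of $m$. ∎

Now take $s=A\log\tau$ with $A=(n+2)/\alpha$. Put $\mathcal L_1=\mathcal L_z^{s,1}$ and $\mathcal L_2=\mathcal L_z^{s,r}$. Since $r^{-n-1}\le\tau^n$, Lemma 7 and (8.4) give
$$\|\mathcal L_2f\|_{L^2(SM)}\le CE\tau^{-c_1}\|f\|_{(z)},\qquad\big\||\mathcal L_2f|_\alpha\big\|_{L^2(M)}\le CE\tau^{n+1}\|f\|_{(z)}.$$
Apply (8.4) to $\mathcal L_1$, using $e^{-\alpha s}=\tau^{-n-2}$. This gives
$$\|\mathcal L_1\mathcal L_2f\|_{(z)}\le CE^2\tau^{-c_1}\|f\|_{(z)}.$$

Put $\delta_1=\min(\theta/4,c_1/(4A))$. For $-\delta_1\le\operatorname{Re}z\le1$ we have $E^2\le C\tau^{c_1/2}$. Hence there is $\tau_0$ such that $\|\mathcal L_1\mathcal L_2\|_{(z)}\le\frac12$ for all $\tau\ge\tau_0$.

Apply (8.5) on each window $\tau\le|\operatorname{Im}z|\le2\tau$, keeping $s$ and $r$ fixed on that window. The continuations agree on overlaps because they agree for $\operatorname{Re}z>0$. So $\mathcal I_z(f)$ continues holomorphically, and for some $A'$,
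$$|\mathcal I_z(f)|\le C(1+|z|)^{A'}\|f\|_\theta\qquad(-\delta_1<\operatorname{Re}z\le1,\ |\operatorname{Im}z|>\tau_0).\tag{8.7}$$

### 8.5. Low frequencies and the cusps

**Lemma 8.** *For each $s\ge3$ there is a compact set $M_s\subset M$ such that*
$$\|\mathcal N_sF\|_{L^2(M)}\le Ce^{-s/4}\|F\|_{L^2(M)}$$
*for all functions $F$ on $M$ that vanish on $M_s$. The constant $C$ does not depend on $s$.*

*Proof.* Outside a compact set, $M$ is a finite disjoint union of cusps. Each is the quotient of a horoball by a group preserving its Busemann function $b_\xi$ [Eb]. On such a cusp, put $\Theta=e^{-b_\xi/4}$.

If $w\in S_yX$ makes angle $\vartheta$ with the direction of $\xi$, comparison with the hyperbolic plane gives
$$e^{b_\xi(\gamma_w(t))-b_\xi(y)}\ge\cosh t-\cos\vartheta\sinh t\ge e^t\sin^2(\vartheta/2).$$
The function $\sin(\vartheta/2)^{-1/2}$ is integrable on $S^{n-1}$. Thus $\mathcal N_s\Theta\le Ce^{-s/4}\Theta$ at depth greater than $s+1$ in each cusp.

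On functions on $M$, the operator $\mathcal N_s$ has a symmetric nonnegative kernel and enlarges supports by at most $s+1$. Let $M_s$ be the complement of the points of depth greater than $2s+2$. The lemma follows from Schur's test with weight $\Theta$. ∎

Now let $\mathcal L=\mathcal L_z^{s,1}$, where $s\ge4/\theta$ is a large constant. Consider the region
$$\mathcal D=\{\operatorname{Re}z>-1/s,\ |\operatorname{Im}z|<2\tau_0\}.$$
On $\mathcal D$, the quantity $(1+|z|)E$ is bounded independently of $s$. It tends to $0$ as $\operatorname{Re}z\to\infty$. Applying (8.4) twice, together with Lemma 8, gives
$$\|\mathcal L^2f\|_{(0)}\le C\big(e^{-s/4}+e^{-\alpha s}\big)\|f\|_{(0)}+C\big\||\mathcal Lf|_0\big\|_{L^2(M_s)},$$
with $C$ independent of $s$. Fix $s$ so large that the first coefficient is at most $\frac12$.

The last term is a compact seminorm on $\mathcal B$. Indeed, the kernel of $\mathcal L$ is continuous and supported in $d(x,y)\le s+1$. So $\mathcal L$ maps the unit ball of $\mathcal B$ to a family that is bounded and equicontinuous on compact subsets of $SX$, and Arzelà–Ascoli applies.

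It follows that, for $0\le u\le1$, the operator $1-u\mathcal L^2$ has closed range and finite-dimensional kernel. By continuity of the index, $1-\mathcal L^2$ is Fredholm of index zero. It is invertible for large $\operatorname{Re}z$. By the analytic Fredholm theorem, its inverse is meromorphic on $\mathcal D$.

By (8.5), $\mathcal I_z(f)$ is meromorphic on $\mathcal D$. Its poles lie in a discrete set independent of $f$ and $g$.

### 8.6. Conclusion

Let $\|f\|_\theta\le1$ and $\mathcal C(t)=\int f\cdot g\circ\varphi_t\,dm$. By Theorem A, $\mathcal C(t)\to0$. Hence its Laplace transform $\mathcal I_z(f)$ has no pole with $\operatorname{Re}z\ge0$.

Choose $0<\delta<\frac12\min(\delta_1,1/s)$ so that $(1-\mathcal L^2)^{-1}$ has no pole with $-2\delta\le\operatorname{Re}z<0$ and $|\operatorname{Im}z|\le\frac32\tau_0$. Then $\mathcal I_z(f)$ is holomorphic for $\operatorname{Re}z>-2\delta$. The bound in (8.7) holds on the whole strip $-\delta\le\operatorname{Re}z\le1$. Near the finitely many remaining poles of the inverse operator, this follows from the maximum principle on small fixed circles.

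Let $\chi_\epsilon$ be a fixed smooth probability density on $[0,1]$, compactly supported in the interior and rescaled to $[0,\epsilon]$. On the strip, its Laplace transform is $O_k((1+\epsilon|z|)^{-k})$ for every $k$. Invert the Laplace transform and shift the contour to $\operatorname{Re}z=-\delta$. For $t\ge1$ this gives
$$|(\mathcal C*\chi_\epsilon)(t)|\le C\epsilon^{-A'-2}e^{-\delta t}.$$
Since $g$ is Hölder, $|\mathcal C-\mathcal C*\chi_\epsilon|\le C\epsilon^\theta$. Taking $\epsilon=e^{-\delta t/(A'+3)}$ proves exponential decay as $t\to+\infty$.

Subtracting the mean handles a general $g$, and exchanging $f$ and $g$ handles negative times. This proves Theorem C. ∎
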